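\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\dt}{\frac{\partial}{\partial t}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left\langle #1 \right\rangle}
\newcommand{\gw}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathcal L}
\renewcommand{\i}{\sqrt{-1}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Pluriclosed flow from bounded potentials]{Pluriclosed flow from bounded
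potentials on generalized K\"ahler manifolds with split tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact generalized K\"ahler manifold with commuting complex structures, of
any dimension, we show that pluriclosed flow can be started from an arbitrary
bounded potential. The solution is smooth for positive times and exists up to
the cohomological time, with estimates which depend on the initial potential
only through its sup norm. For smooth data this proves a conjecture of Streets.
The proof uses a maximum principle on the space of holomorphic discs, a uniform
Brody lemma for metrics with bounded potential, and a regularization theorem for
functions which are plurisubharmonic along one foliation and plurisuperharmonic
along the other. The maximum principle also yields the Streets--Tian existence
conjecture for smooth pluriclosed metrics on every compact complex manifold.
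\end{abstract}

\maketitle

\section{Introduction}

A metric on a compact manifold $M$ which is Hermitian for two complex structures
$J_{\pm}$ is called generalized K\"ahler if the three-forms $d^c_+ \gw_+$ and
$-d^c_- \gw_-$ agree and are closed \cite{GHR, Gualtieri}. Such metrics are
pluriclosed, and the pluriclosed flow of Streets and Tian \cite{ST1, ST2} induces
a flow of generalized K\"ahler structures \cite{STGK}. When $J_+$ and $J_-$
commute the tangent bundle splits as $T_+ \oplus T_-$, and Streets \cite{Split}
showed that the flow is equivalent to the nonconvex scalar equation
\begin{align} \label{flow}
\dt f = \log \frac{\det g_+ \det h_-}{\det g_- \det h_+}, \qquad
\gw_t = \hat{\gw} - t P(h) + \square f > 0.
\end{align}
Here $\hat{\gw}$ is the K\"ahler form of a fixed generalized K\"ahler metric,
$g = g_+ \oplus g_-$ is the metric of $\gw_t$, $h = h_+ \oplus h_-$ is a
background Hermitian metric, and
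\begin{align*}
\square = \i \left( \del_+ \delb_+ - \del_- \delb_- \right), \qquad
P(h) = - \square \log \frac{\det h_+}{\det h_-}.
\end{align*}
A solution cannot be continued beyond the time
\begin{align*}
\tau^* = \sup \{ t > 0 \ | \ \hat{\gw} - t P(h) + \square a > 0
\mbox{ for some } a \in C^{\infty}(M) \}.
\end{align*}

Streets conjectured that smooth solutions exist on all of $[0,\tau^*)$, and
proved this for five families of complex surfaces (\cite{Split} Conjecture 3.11,
Theorem 1.3). He later constructed a viscosity solution on this interval in all
dimensions \cite{Visc}. Smooth existence has been established on several special
backgrounds, for instance Bismut-flat manifolds \cite{GJS} and certain fibrations
\cite{FSV}, and recently whenever $(M,J_+)$ admits a K\"ahler metric
\cite{StreetsK}. These smooth existence results all start from a smooth metric.
Our main theorem places no condition on the manifold, and allows the initial
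metric to be singular and degenerate.

\begin{thm} \label{mainthm1} Let $(M^{2n}, \hat{g}, J_{\pm})$ be a compact
generalized K\"ahler manifold with $[J_+,J_-] = 0$. Let $f_0 \in L^{\infty}(M)$
satisfy $\hat{\gw} + \square f_0 \geq 0$ in the sense of currents. Then
(\ref{flow}) has a smooth solution $f$ on $M \times (0,\tau^*)$ such that
$f_t \to f_0$ in $L^1$ as $t \to 0$, with the following properties.
\begin{enumerate}
\item For $0 < \eps < \tau < \tau^*$ and $k \in \mathbb N$,
\begin{align*}
\brs{f_t} \leq C \ \mbox{ and } \ g_t \geq c\, t\, h \ \mbox{ on } (0,\tau],
\qquad \|f_t\|_{C^k} \leq C_{k,\eps} \ \mbox{ on } [\eps,\tau].
\end{align*}
The positive constants $c, C, C_{k,\eps}$ depend on $\tau$ and the background
data, and on $f_0$ only through an upper bound for $\|f_0\|_{L^{\infty}}$.
\item If $f_0$ is continuous then $f$ is continuous on $M \times [0,\tau^*)$, and
it is the only such solution.
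\item If $f_0$ is smooth and $\hat{\gw} + \square f_0 > 0$ then $f$ is smooth on
$M \times [0,\tau^*)$.
\end{enumerate}
In particular, Conjecture 3.11 of \cite{Split} holds in every dimension and rank.
\end{thm}

\begin{rmk} If $T_- = 0$ then (\ref{flow}) is K\"ahler-Ricci flow. There the
existence time is due to Tian-Zhang \cite{TianZhang}, and the smoothing of rough
data to Song-Tian \cite{SongTian}, Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu
\cite{DL}. That case already shows that $f_0$ must be restricted in some way,
since positive Lelong numbers persist for a definite time. We do not treat
unbounded potentials with vanishing Lelong numbers, and we do not prove
uniqueness when $f_0$ is discontinuous.
\end{rmk}

To start the flow we have to approximate $f_0$. Richberg's gluing by maxima
\cite{Richberg} is not available, because taking a maximum destroys
plurisuperharmonicity along $T_-$. The next result replaces it.

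\begin{thm} \label{mainthm2} Let $f_0$ be as in Theorem \ref{mainthm1}. There
are $f^j \in C^{\infty}(M)$ with $\hat{\gw} + \square f^j > 0$ and
$\sup \brs{f^j} \leq \|f_0\|_{L^{\infty}} + 1$, which converge to $f_0$ in $L^1$.
The convergence is uniform if $f_0$ is continuous.
\end{thm}

One part of our argument does not use the splitting. It gives the general
existence conjecture of Streets and Tian (\cite{ST2} Conjecture 5.2), which was
proved for K\"ahler manifolds in \cite{StreetsK}.

\begin{thm} \label{mainthm3} Let $\gw_0$ be a pluriclosed metric on a compact
complex manifold. Let $\tau_A^*$ be the supremum of those $t$ for which the Aeppli
class $[\gw_0] + t [\i \del \delb \log \det g_0]$ contains a pluriclosed metric.
Then the pluriclosed flow starting at $\gw_0$ exists smoothly on $[0,\tau_A^*)$.
\end{thm}

The lower bound for the metric comes from holomorphic discs. Along pluriclosed
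flow the area of a disc satisfies an exact heat equation on the space of discs
(Proposition \ref{areaid}). An exponential barrier in the manner of Pogorelov then
bounds the metric from below, provided that discs of small area have bounded
derivative at the center (Proposition \ref{lowerbound}). Extremal discs, and the
second variation of area along a holomorphic frame which is unitary on the
boundary, are tools from recent work on rational curves and on Kobayashi's
ampleness conjecture. We refer to Du-Guo-Xie \cite{DGX}, OpenAI \cite{OpenAI},
Li-Sun-Wang-Zhou \cite{LSWZ} and, for Hermitian metrics, Qin-Tian \cite{QT1, QT2}.
What we add is the parabolic identity for pluriclosed metrics and the barrier.

Three further difficulties are specific to rough data. First, a bound for $f$ has
no evident bearing on the area of a disc which is tangent to neither foliation.
We handle this by spreading the disc out to a surface on which the pluriclosed
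condition becomes a mean value formula (Proposition \ref{brody}). Second,
$\dot{f}$ controls only the ratio $\det g_+ / \det g_-$, so the K\"ahler proof of
the upper bound for $g$ does not apply. We bound $g$ by the square of the
gradient of $f$ and then interpolate, following the strategy of Hou-Ma-Wu
\cite{HMW} and Dinew-Ko{\l}odziej \cite{DK} for Hessian equations. Third, we have
to prove Theorem \ref{mainthm2}. This is done by patching local mollifications and
adding a quadratic correction. The gradient bound needed there is in the spirit
of Demailly's regularization \cite{Demailly}.

The paper is arranged as follows. In \S \ref{background} we fix notation and state
the results we quote. The maximum principle for discs is in \S \ref{discs}. We
derive evolution equations in \S \ref{evolution} and a priori estimates in
\S \ref{estimates}. Theorem \ref{mainthm2} is proved in \S \ref{regularization},
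and Theorems \ref{mainthm1} and \ref{mainthm3} in \S \ref{proofs}.

\section{Background} \label{background}

\subsection{Pluriclosed flow}

Let $M$ be a compact complex manifold of complex dimension $n$, with a fixed
Hermitian metric $h$. For a Hermitian metric $g$ we write
\begin{align*}
\gw = \i g_{i \bar{j}} dz^i \wedge d\bar{z}^j, \qquad
T_{k i \bar{l}} = \del_k g_{i \bar{l}} - \del_i g_{k \bar{l}}, \qquad
\theta_i = g^{\bar{l} k} T_{k i \bar{l}}.
\end{align*}
The metric is pluriclosed if $\del \delb \gw = 0$, and pluriclosed flow is the
equation
\begin{align} \label{PCF}
\dt g_{i \bar{j}} = \del_i \del_{\bar{j}} \log \det g + \del_{\bar{j}} \theta_i
+ \del_i \bar{\theta}_{\bar{j}}.
\end{align}
It has a unique solution for a short time \cite{ST1}. We denote by $\nabla$ the
Chern connection of $g_t$, and set $\Delta = g^{\bar{j} i} \nabla_i
\nabla_{\bar{j}}$ and $L = \dt - \Delta$. Higher regularity will come from the
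following result, which has its origin in \cite{BI}.

\begin{thm} (\cite{JS} Lemma 3.5 and Theorem 1.1; see also \cite{GJS})
\label{JSthm} Let $\hat{\gw}$ be a pluriclosed metric. Let $\gw_t$ solve
(\ref{PCF}) on $[t_0,T)$, and let $\beta_t$ be $(2,0)$-forms such that
\begin{align} \label{betaeq}
\dt \beta = - \i \del \theta, \qquad \del \gw_t + \delb \beta_t = \del \hat{\gw}.
\end{align}
Set
\begin{align*}
S = \tr_{\hat{g}} g + \tr_g \hat{g} + \hat{g}^{\bar{j} i} g^{\bar{l} k}
\beta_{ik} \overline{\beta_{jl}}.
\end{align*}
Then $L S \leq C (\tr_g \hat{g}) S$, where $C$ depends only on $\hat{g}$. If
$S \leq \Lambda$ on $M \times [t_0,T)$, then $\|g_t\|_{C^k} \leq
C(\hat{g},\Lambda,k,\eps)$ for $t \geq t_0 + \eps$.
\end{thm}

In the notation of those papers $S = \tr_G \hat{G}$, where $G$ and $\hat{G}$ are
the generalized metrics of $(g,\beta)$ and $(\hat{g},0)$. The first equation of
(\ref{betaeq}) makes $\del \gw_t + \delb \beta_t$ independent of $t$.

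\subsection{Generalized K\"ahler manifolds with commuting complex structures}

When $[J_+,J_-] = 0$ we work on the complex manifold $(M,J_+)$, and use the
following facts from \cite{AG} and \cite{Split}. The splitting
$T^{1,0} M = T_+ \oplus T_-$ is holomorphic and integrable. Thus $M$ is covered by
\emph{product charts} $(z_+,z_-) \in U_+ \times U_-$, whose transition maps are
locally products of a map in $z_+$ and a map in $z_-$. A generalized K\"ahler
metric is block diagonal, pluriclosed, and K\"ahler on the leaves, so that
\begin{align} \label{thetasplit}
\theta = - \del_+ \log \det g_- - \del_- \log \det g_+.
\end{align}
Every positive form $\hat{\gw} - t P(h) + \square f$ is generalized K\"ahler, and
if $f$ solves (\ref{flow}) then $\gw_t$ solves (\ref{PCF}) (\cite{Split} Corollary
3.3, Lemma 3.4). We write the arguments for $T_{\pm} \neq 0$. If one summand
vanishes the corresponding terms are simply absent.

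\subsection{Holomorphic maps and plurisubharmonic functions}

Let $\D_r \subset \C$ be the disc of radius $r$ about $0$, $\D = \D_1$, and let
$dA$ be Lebesgue measure. We use the following known facts.

\begin{enumerate}
\item[(F1)] (\cite{MS} Lemma 4.3.1) There are $\eps_0, C > 0$ such that a
holomorphic map $w : \D_r \to M$ with $E = \int \brs{w'}_h^2 dA \leq \eps_0$
satisfies $\brs{w'}_h^2 \leq C E r^{-2}$ on $\D_{r/2}$.
\item[(F2)] (\cite{Brody}) Let $w_j : \D \to M$ be holomorphic with
$|w_j'(0)|_h \to \infty$. After precomposition with injective holomorphic maps
$\D_{R_j} \to \D$, $R_j \to \infty$, a subsequence has uniformly bounded derivative
and converges locally uniformly to a nonconstant map $\C \to M$.
\item[(F3)] A holomorphic map $\C \to M$ of finite area extends holomorphically to
$\mathbb{CP}^1$. This is Bishop's theorem \cite{Bishop} applied to the graph.
\item[(F4)] (\cite{Forst} Theorem 1.2) Let $w : \overline{\D} \to M$ be continuous,
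and holomorphic in $\D$. There is a biholomorphism $(\zeta,z) \mapsto
(\zeta,\Psi(\zeta,z))$ from an open subset of $\C \times \C^n$ onto a neighborhood
of the graph of $w$ in $\C \times M$.
\item[(F5)] (\cite{GK}) A positive definite matrix function on $\del \D$ with
absolutely convergent Fourier series equals $Y^* Y$, where $Y$ and $Y^{-1}$ are
continuous on $\overline{\D}$ and holomorphic in $\D$.
\item[(F6)] (\cite{Kerzman}) On a ball of radius $r$ in $\C^m$, a $\delb$-closed
$(0,1)$-form $\alpha$ which is smooth up to the boundary equals $\delb v$ with
$\|v\|_{L^1} \leq C_m r \|\alpha\|_{L^1}$.
\end{enumerate}

\begin{lemma} \label{osc} Let $u$ be plurisubharmonic on the unit ball of $\C^m$,
with $\brs{u} \leq B$. For each $r \leq \frac{1}{10}$ there is a number $u_*$ such
that
\begin{align*}
r^{-2m} \int_{B_r} \brs{u - u_*} \leq \frac{C_m B}{\brs{\log r}}.
\end{align*}
\begin{proof} The maximum $u^*(r)$ of $u$ on $\overline{B_r}$ is convex in
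$\log r$, so $u^*(3r) - u^*(r) \leq C B / \brs{\log r}$. Take $u_* = u^*(3r)$, and
apply the submean value inequality on the ball of radius $2r$ about a point where
$u^*(r)$ is attained.
\end{proof}
\end{lemma}

\section{Pluriclosed flow and holomorphic discs} \label{discs}

In this section $M$ is any compact complex manifold. By a \emph{disc} we mean a
holomorphic map $w : \D \to M$ of finite area. We set
\begin{align*}
A_g(w) = \frac{1}{\pi} \int_{\D} \brs{w'}_g^2 dA, \qquad p(w) = \brs{w'(0)}_h^2,
\end{align*}
and write $A_t = A_{g_t}$ along a flow.

\subsection{Extremal discs}

\begin{defn} Let $\varphi : [0,\infty) \to \mathbb R$ be smooth. A disc $w$ is
\emph{$\varphi$-extremal} for $g$ if, for some $\eta > 0$, it minimizes
$A_g - \varphi \circ p$ among all discs of area at most $A_g(w) + \eta$.
\end{defn}

\begin{lemma} \label{lip} A $\varphi$-extremal disc is Lipschitz on
$\overline{\D}$.
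\begin{proof} Fix a point of $\del \D$. Identify $\D$ with the upper half plane so
that this point goes to $0$ and the center goes to $\i$. For $r \leq \frac{1}{2}$,
the map $\zeta + r^2/\zeta$ sends the complement of the half disc of radius $r$
onto the half plane. Hence the Riemann map $\psi$ from $\D$ to this complement,
fixing the center, has $\brs{\psi'(0)} = (1 - r^2)/(1 + r^2)$. Comparing $w$ with
$w \circ \psi$, the area of $w$ on the half disc is at most
\begin{align*}
\varphi(p(w)) - \varphi\big(\brs{\psi'(0)}^2 p(w)\big) \leq C r^2.
\end{align*}
So for $\zeta$ near $\del \D$ the area of $w$ on $B(\zeta, 1 - \brs{\zeta})$ is at
most $C(1 - \brs{\zeta})^2$, and (F1) bounds $\brs{w'(\zeta)}_h$.
\end{proof}
\end{lemma}

Let $w$ be a Lipschitz disc. By (F4) we can write $w(\zeta) = \Psi(\zeta,q(\zeta))$
with $q$ holomorphic and Lipschitz. A section $V = \del_z \Psi \cdot c$ of
$w^* T^{1,0} M$ is called \emph{admissible} if $c : \D \to \C^n$ is holomorphic and
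$c'$ lies in the Hardy space $H^2$. Then $c$ is continuous on $\overline{\D}$, and
for small $s \in \C$ we have discs $w_s = \Psi(\zeta, q + s c)$ whose area is smooth
in $s$. We define
\begin{align*}
\LL(V) = \del_s \del_{\bar{s}} A_g(w_s) \big|_{s=0}.
\end{align*}

\begin{lemma} \label{frame} There are admissible sections $V_1,\dots,V_n$ which
form a frame on $\overline{\D}$ and are $g$-unitary on $\del \D$.
\begin{proof} The Gram matrix $H$ of the frame $\del_z \Psi$ is Lipschitz on
$\del \D$, so $H = Y^* Y$ by (F5). Let $Y_{\sigma}(\zeta) = Y(e^{\i \sigma}\zeta)$,
and define $H_{\sigma}$ likewise. Then
\begin{align*}
(Y^*)^{-1} (H_{\sigma} - H) Y_{\sigma}^{-1} = \big( (Y_{\sigma} - Y) Y^{-1} \big)^*
+ (Y_{\sigma} - Y) Y_{\sigma}^{-1}.
\end{align*}
The two terms on the right have only negative, respectively positive, Fourier
modes. Therefore $\|Y_{\sigma} - Y\|_{L^2(\del \D)} \leq C \brs{\sigma}$, and
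$Y' \in H^2$. The columns of $\del_z \Psi \cdot Y^{-1}$ are the required frame.
\end{proof}
\end{lemma}

\subsection{An area identity}

\begin{prop} \label{areaid} Let $g_t$ solve (\ref{PCF}) and let $w$ be a Lipschitz
disc. At a given time, let $V_1,\dots,V_n$ be as in Lemma \ref{frame}. Then
\begin{align*}
\dt A_t(w) = \sum_{k=1}^n \LL(V_k), \qquad
\LL(\zeta^m V_k) = \LL(V_k) + m \quad (m \geq 0).
\end{align*}
\begin{proof} Let $V$ be admissible, and let $\gamma$ be the pullback of $g$ by
$(\zeta,s) \mapsto w_s(\zeta)$. The pluriclosed condition reads
\begin{align*}
\del_s \del_{\bar{s}} \gamma_{\zeta \bar{\zeta}} = \Re \del_{\bar{\zeta}} \left(
2 \del_s \gamma_{\zeta \bar{s}} - \del_{\zeta} \gamma_{s \bar{s}} \right).
\end{align*}
At $s = 0$ we have $\gamma_{s \bar{s}} = \brs{V}^2_g$ and $\del_s \gamma_{\zeta
\bar{s}} - \del_{\zeta} \gamma_{s \bar{s}} = T(V,w',\overline{V})$. Write
$[F]_r$ for the mean of $\Re (\zeta F)$ over the circle $\brs{\zeta} = r$, so that
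$\frac{1}{\pi} \int_{\D_r} \Re \del_{\bar{\zeta}} F \, dA = [F]_r$. We obtain
\begin{align} \label{Lformula}
\LL(V) = \lim_{r \to 1} \left[ \del_{\zeta} \brs{V}_g^2 + 2 T(V,w',\overline{V})
\right]_r.
\end{align}
Since $\zeta \del_{\zeta} \brs{\zeta}^{2m} = m \brs{\zeta}^{2m}$, the second
identity follows.

Let $\mathcal G$ be the Gram matrix of the $V_k$. In local coordinates
$\log \det \mathcal G$ and $\log \det g \circ w$ differ by a harmonic function, so
(\ref{PCF}) gives
\begin{align*}
\dt A_t(w) = \lim_{r \to 1} \left[ \tr ( \mathcal G^{-1} \del_{\zeta} \mathcal G )
+ 2 \theta(w') \right]_r.
\end{align*}
As $r \to 1$, $\mathcal G$ tends uniformly to the identity, while $w'$ is bounded
and $\del_{\zeta} \mathcal G$ is bounded in $L^2$ of the circles. So we may replace
$\mathcal G^{-1}$ by the identity and $\theta(w')$ by $\sum_k
T(V_k,w',\overline{V_k})$. The result is the sum over $k$ of (\ref{Lformula}).
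\end{proof}
\end{prop}

Fix $\kappa \geq 0$ so that the Chern curvature of $h$ satisfies
$R^h(X,\overline{X},\xi,\overline{\xi}) \leq \kappa \brs{X}_h^2 \brs{\xi}_h^2$ for
all $X, \xi$, and put $K = (n-1)\kappa + 1$.

\begin{prop} \label{extremal} Let $g_t$ solve (\ref{PCF}). Suppose that at some
time $w$ is $\varphi$-extremal, with $p = p(w) > 0$. At that time:
\begin{enumerate}
\item $\dt A_t(w) \geq - 2n$.
\item If $\varphi(p) = \lambda(e^{Kp} - 1)$ with $\lambda > 0$, then
$\dt A_t(w) \geq p$.
\end{enumerate}
\begin{proof} Lemmas \ref{lip} and \ref{frame} provide the frame $V_k$. For every
admissible $V$, extremality gives
\begin{align} \label{second}
\LL(V) \geq \varphi' \, \del_s \del_{\bar{s}} p(w_s) + \varphi'' \brs{\del_s
p(w_s)}^2
\end{align}
at $s = 0$. The variation $\zeta^2 V_k$ fixes $w(0)$ and $w'(0)$. Hence
$\LL(V_k) + 2 \geq 0$, which proves (1).

For (2) let $\xi = w'(0)$. The variation $V_k$ has $\del_s \del_{\bar{s}} p(w_s)
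\geq - \kappa p \brs{V_k(0)}_h^2$. The variation $\zeta V_k$ fixes $w(0)$ and has
$w_s'(0) = \xi + s V_k(0)$. Put $x_k = \varphi' \brs{V_k(0)}_h^2$. By (\ref{second})
and Proposition \ref{areaid},
\begin{align} \label{twoineq}
\LL(V_k) \geq - \kappa p \, x_k, \qquad
\LL(V_k) \geq x_k - 1 + \varphi'' \brs{\IP{V_k(0),\xi}_h}^2.
\end{align}
Using the first inequality if $x_k \leq 1$ and the second otherwise, we get
$\LL(V_k) \geq - \kappa p$ for every $k$.

We improve this for one index. After a constant unitary change of frame,
$\IP{V_k(0),\xi}_h = 0$ for $k \geq 2$. Write $w' = \sum c_k V_k$ with $c_k$
holomorphic. The function $\sum \brs{c_k}^2$ is subharmonic, and it equals
$(1 + o(1)) \brs{w'}_g^2$ near $\del \D$. Comparing $w$ with $w(r \zeta)$ we find
\begin{align*}
\brs{c_1(0)}^2 \leq \liminf_{r \to 1} \frac{A_g(w) - A_g(w(r \, \cdot))}{1 - r^2}
\leq \lim_{r \to 1} \frac{\varphi(p) - \varphi(r^2 p)}{1 - r^2} = p \varphi'.
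\end{align*}
Since $p = c_1(0) \IP{V_1(0),\xi}_h$, it follows that $\brs{\IP{V_1(0),\xi}_h}^2
\geq p / \varphi'$, and so $x_1 \geq 1$. Now (\ref{twoineq}) gives $\LL(V_1) \geq p
\varphi'' / \varphi' = Kp$. Summing over $k$, $\dt A_t(w) \geq Kp - (n-1)\kappa p =
p$.
\end{proof}
\end{prop}

\subsection{Metric lower bound}

\begin{prop} \label{lowerbound} Let $g_t$ solve (\ref{PCF}) on $[t_1,T)$, with
$T - t_1 \leq \tau$. Suppose there are $\delta, R > 0$ such that for all
$t \in [t_1,T)$ and all discs $w$,
\begin{align} \label{H}
A_t(w) \leq \delta \quad \Longrightarrow \quad p(w) \leq R.
\end{align}
Then $g_t \geq c (t - t_1) h$, where $c > 0$ depends only on $n, \kappa, \delta, R,
\tau$.
\begin{proof} Let $\varphi(p) = \lambda (e^{Kp} - 1)$, with $\lambda > 0$ so small
that $\varphi(p) < p$ on $(0,R]$ and $\tau \varphi(R) < \delta$. Fix $t_2 < T$ and
consider
\begin{align*}
A_t(w) - (t - t_1) \varphi(p(w)) \qquad \mbox{on} \qquad
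\{ (w,t) \ | \ t_1 \leq t \leq t_2, \ A_t(w) \leq \delta \}.
\end{align*}
Area is invariant under automorphisms of $\D$, so by (\ref{H}) these discs satisfy
$(1 - \brs{\zeta}^2)^2 \brs{w'}_h^2 \leq R$ and form a normal family. Area is lower
semicontinuous under locally uniform convergence. Hence the infimum is attained, at
some $(w,t)$.

Suppose that it is negative. Then $t > t_1$, $p(w) > 0$ and $A_t(w) < \delta$. So
$w$ is $(t - t_1)\varphi$-extremal for $g_t$, and minimality in $t$ gives
$\dt A_t(w) \leq \varphi(p(w)) < p(w)$. This contradicts Proposition \ref{extremal}.
Thus $A_t(w) \geq (t - t_1) \varphi(p(w))$ whenever $A_t(w) \leq \delta$. Testing
on small linear discs in a coordinate chart gives $g_t \geq \lambda K (t - t_1) h$.
\end{proof}
\end{prop}

\section{Evolution equations} \label{evolution}

We return to the case $[J_+,J_-] = 0$, and write $\hat{\gw}_t = \hat{\gw} - tP(h)$.
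In this section $f$ is a smooth solution of (\ref{flow}) on a subinterval of
$[0,\tau]$ on which $g \geq \lambda h$ for some $\lambda > 0$. Constants depend only
on $\lambda, \tau, \hat{g}$ and $h$. Local computations take place in a fixed finite
atlas of product charts.

\begin{lemma} \label{fev} One has $Lf = \dot{f} + O(1)$ and $L \dot{f} = \tr_g
\chi$, where $\chi$ is a fixed smooth $(1,1)$-form. In a product chart,
$L(\del_i f) = O(1)$ for each $i$.
\begin{proof} The diagonal blocks of $\del \delb f$ are $\pm (g - \hat{g}_t)_{\pm}$,
so $\Delta f = O(1)$. The linearization of the right side of (\ref{flow}) is
$\Delta$. Differentiating (\ref{flow}) therefore gives
\begin{align*}
L \dot{f} &= - \tr_{g_+} P(h) + \tr_{g_-} P(h),\\
L (\del_i f) &= \tr_{g_+} \del_i \hat{g}_t - \tr_{g_-} \del_i \hat{g}_t - \del_i \log
\frac{\det h_+}{\det h_-}. \qedhere
\end{align*}
\end{proof}
\end{lemma}

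\begin{lemma} \label{gradfdotev} Let $\Upsilon = \nabla - \nabla^h$, and
$\brs{\Upsilon}^2 = g^{\bar{l} k} g^{\bar{j} i} h_{m \bar{p}} \Upsilon_{ki}^m
\overline{\Upsilon_{lj}^p}$. Then
\begin{align*}
L \tr_g h \leq - \brs{\Upsilon}^2 + C, \qquad
L |\del \dot{f}|_g^2 \leq |\del \dot{f}|_g^2 + C ( 1 + \brs{\Upsilon}^2 ).
\end{align*}
\begin{proof} The first inequality follows from (\cite{Split} Lemma 4.3). For the
second put $v = \dot{f}$. Commuting derivatives,
\begin{align*}
(L \del v)_i = \del_i \tr_g \chi + g^{\bar{l} k} g^{\bar{p} m} T_{k i \bar{p}}
v_{m \bar{l}}.
\end{align*}
We insert this in the evolution equation for the norm of a $(1,0)$-form
(\cite{Split} Lemma 4.7). In a $g$-unitary frame it gives
\begin{align*}
L \brs{\del v}_g^2 =&\ - \brs{\nabla \del v}^2 - \sum_{k,m} \brs{v_{m \bar{k}}}^2
- \sum_{k,m} \Big| \sum_i T_{k i \bar{m}} v_{\bar{i}} \Big|^2\\
&\ + 2 \Re \sum_{i,k,m} T_{k i \bar{m}} v_{\bar{i}} v_{m \bar{k}}
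+ 2 \Re \IP{\del \tr_g \chi, \del v}_g.
\end{align*}
The three middle terms have nonpositive sum. Finally, $\del_k \tr_g \chi =
g^{\bar{j} i} (\nabla^h_k \chi_{i \bar{j}} - \Upsilon_{ki}^m \chi_{m \bar{j}})$, so
$\brs{\del \tr_g \chi}_g \leq C (1 + \brs{\Upsilon})$.
\end{proof}
\end{lemma}

Define the global $(2,0)$-form
\begin{align*}
\beta_t = \i \del_+ \del_- \Big( f + t \log \frac{\det h_+}{\det h_-} \Big).
\end{align*}
By (\ref{thetasplit}) and the identity $\del \square = - \i \delb \del_+ \del_-$, it
satisfies (\ref{betaeq}). Note that the right side $\del \hat{\gw}$ of the second
equation there does not involve $f$. Let $S$ be the function of Theorem \ref{JSthm}.

\begin{lemma} \label{gradfev} One has $LS \leq CS$ and $L \brs{\del f}_h^2 \leq
- c S + C (1 + \brs{\del f}_h^2)$, with $c > 0$.
\begin{proof} The first claim is Theorem \ref{JSthm}. In a product chart set
\begin{align*}
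E = g^{\bar{l} k} h^{\bar{j} i} \left( f_{ik} \overline{f_{jl}} + f_{i \bar{l}}
f_{k \bar{j}} \right),
\end{align*}
where subscripts are partial derivatives. By Lemma \ref{fev},
\begin{align*}
L \brs{\del f}_h^2 \leq - E + C \brs{\del f}_h \big( 1 + \brs{\del f}_h + E^{1/2}
\big) \leq - \tfrac{1}{2} E + C (1 + \brs{\del f}_h^2).
\end{align*}
Since $g$ and $h$ are block diagonal, $E$ is a sum of nonnegative contributions from
the blocks of $f_{ik}$ and $f_{i \bar{l}}$. The diagonal blocks of $f_{i \bar{l}}$
are $\pm(g - \hat{g}_t)_{\pm}$, and contribute at least $\frac{1}{2} \tr_h g - C$.
The off-diagonal blocks of $f_{ik}$ are, up to constant factors and bounded terms,
the components of $\beta$. As $\tr_g \hat{g} \leq C$, we get $E \geq c S - C$.
\end{proof}
\end{lemma}

\section{A priori estimates} \label{estimates}

\subsection{Setup}

Fix $\tau < \tau^*$ and $B > 0$. Multiplying $\det h_+$ by $e^{a/\tau}$ changes
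$\hat{\gw}_t$ by $\frac{t}{\tau} \square a$ and a solution $f$ by $- \frac{t}{\tau}
a$. So we may assume that $\hat{\gw}_{\tau} > 0$, and then $\hat{\gw}_t > 0$ on
$[0,\tau]$. Let $f$ be a smooth solution of (\ref{flow}) on $M \times [0,T)$, with
$T \leq \tau$ and $\brs{f(\cdot,0)} \leq B$. In this section constants depend on
$\tau, B, \hat{g}, h$, but not otherwise on $f$ or $T$.

\begin{lemma} \label{fbound} Given the setup above, $\brs{f} \leq B'$ for a uniform
constant $B'$.
\begin{proof} At a spatial maximum of $f$ we have $g_+ \leq (\hat{g}_t)_+$ and
$g_- \geq (\hat{g}_t)_-$, so $\dot{f} \leq C$. At a minimum $\dot{f} \geq - C$ in the
same way.
\end{proof}
\end{lemma}

\subsection{Discs of small area}

The next proposition makes no use of the flow.

\begin{prop} \label{brody} There are $\delta, R > 0$ with the following property.
Let $g$ be a metric with K\"ahler form $\hat{\gw}_t + \square u$, where $t \in
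[0,\tau]$, $u$ is smooth and $\brs{u} \leq B'$. Then every disc with $A_g(w) \leq
\delta$ has $p(w) \leq R$.
\begin{proof} Suppose not. By (F2) there are metrics $\gw_j = \hat{\gw}_{t_j} +
\square u_j$ with $t_j \to t_{\infty}$ and $\brs{u_j} \leq B'$, and holomorphic maps
$w_j : \D_{R_j} \to M$ with uniformly bounded derivative, such that
\begin{align*}
\int_{\D_{R_j}} |w_j'|^2_{g_j} dA \to 0
\end{align*}
and $w_j$ converges to a nonconstant map $w : \C \to M$. Put $\bar{g} =
\hat{g}_{t_{\infty}}$ and $\nu = \brs{w'}^2_{\bar{g}} dA$. We will show that
$\nu = 0$.

\smallskip
\noindent \emph{Step 1: Doubling the curve.} Let $\Omega \subset \C$ be a connected
open set such that $w(\Omega)$ is relatively compact in a product chart. Write
$w_j = (w_j^+,w_j^-)$ in this chart, and set
\begin{align*}
W_j(\zeta,\eta) = (w_j^+(\zeta), w_j^-(\eta)), \qquad \phi_j = u_j \circ W_j.
\end{align*}
These are defined on any compact subset of $\Omega \times \Omega$ for large $j$, and
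$W_j$ converges to the map $W$ formed in the same way from $w$. Near the diagonal
$W_j$ does not depend on the chart. Since the $w_j'$ are uniformly bounded, we may
thus assume that $\phi_j \to \phi$ weakly-$*$ in $L^{\infty}_{\mathrm{loc}}$ on a
neighborhood of the diagonal of $\C \times \C$. For any given $\Omega$, a further
subsequence converges on $\Omega \times \Omega$. The limit agrees with $\phi$ near
the diagonal, and we denote it by $\phi$ as well. In all cases $\brs{\phi} \leq B'$.

Let $a_j = \brs{\del_{\zeta} W_j}^2_{g_j}$ and $b_j = \brs{\del_{\eta} W_j}^2_{g_j}$.
The form $W_j^* \gw_j$ is diagonal with these entries, and it is pluriclosed. Thus
\begin{align} \label{abeq}
(a_j)_{\eta \bar{\eta}} + (b_j)_{\zeta \bar{\zeta}} = 0, \qquad
(a_j + b_j)(\zeta,\zeta) = |w_j'(\zeta)|^2_{g_j}.
\end{align}
Moreover
\begin{align} \label{abphi}
a_j = \brs{\del_{\zeta} W_j}^2_{\hat{g}_{t_j}} + (\phi_j)_{\zeta \bar{\zeta}}, \qquad
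b_j = \brs{\del_{\eta} W_j}^2_{\hat{g}_{t_j}} - (\phi_j)_{\eta \bar{\eta}}.
\end{align}

\smallskip
\noindent \emph{Step 2: The limit is smooth.} Let $D \Subset \Omega$ be a smoothly
bounded domain, with Green's function $G(\zeta,\eta)$ and Poisson kernel
$\mathcal P(\zeta,\eta)$. Multiply the first equation of (\ref{abeq}) by $G$ and
integrate over $D \times D$. Green's formula, applied in $\eta$ to the first term and
in $\zeta$ to the second, gives
\begin{align*}
\int_D \int_{\del D} \mathcal P(\zeta,\eta) \big( a_j(\zeta,\eta) + b_j(\eta,\zeta)
\big) \brs{d\eta} dA(\zeta) = \int_D |w_j'|^2_{g_j} dA \to 0.
\end{align*}
Given $\zeta_0 \neq \eta_0$ in $\Omega$, choose a connected domain $D_0 \Subset
\Omega$ containing both, and a point $\eta_1 \neq \eta_0$ very close to $\eta_0$.
Apply the formula to $D = D_0 \setminus \overline{B(\eta_1,s)}$, and integrate over
$s$ near $\brs{\eta_1 - \eta_0}$. The Poisson kernels are bounded below for $\zeta$
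near $\zeta_0$, and $a_j, b_j \geq 0$. We conclude that $a_j, b_j \to 0$ in
$L^1_{\mathrm{loc}}$ off the diagonal. By (\ref{abphi}),
\begin{align} \label{phieq}
\phi_{\zeta \bar{\zeta}} = - \brs{\del_{\zeta} W}^2_{\bar{g}}, \qquad
\phi_{\eta \bar{\eta}} = \brs{\del_{\eta} W}^2_{\bar{g}}
\end{align}
off the diagonal. The sum of these is a Poisson equation on an open subset of
$\mathbb R^4$ with smooth right side. Since $\phi$ is bounded and the diagonal is
polar, $\phi$ is smooth and (\ref{phieq}) holds on all of $\Omega \times \Omega$.

Define $\Gamma(\zeta) = (\phi_{\eta} - \phi_{\zeta})(\zeta,\zeta)$, a smooth function
on $\C$. The mixed derivatives of $\phi$ contribute only to the imaginary part of
$\del_{\bar{\zeta}} \Gamma$, so $\Re \del_{\bar{\zeta}} \Gamma =
\brs{w'}^2_{\bar{g}}$. By Stokes' theorem,
\begin{align} \label{stokes}
\nu(\D_{\rho}) \leq \int_{\del \D_{\rho}} \brs{\Gamma} \brs{d \zeta} \qquad
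\mbox{for all } \rho > 0.
\end{align}

\smallskip
\noindent \emph{Step 3: The curve has finite area.} Fix a small $\eps_1 > 0$, and let
$r(\zeta)$ be the supremum of those $r$ for which $\nu(B(\zeta,r)) \leq \eps_1$. By
(F1) it is finite, we have $\brs{w'}_h \leq C \eps_1^{1/2} / r(\zeta)$ on $\Omega =
B(\zeta,r(\zeta)/2)$, and $w(\Omega)$ is relatively compact in a chart of our atlas.
The gradient estimate for the Poisson equation on $\Omega \times \Omega$ then gives
$\brs{\Gamma(\zeta)} \leq C / r(\zeta)$.

Let $m(\rho) = 1 + \nu(\D_{\rho})$ and $E_s = \{ \zeta \in \D_{2 \rho} \ | \ r(\zeta)
< s \}$. For $s \leq \rho$, Fubini's theorem gives
\begin{align*}
\eps_1 \brs{E_s} \leq \int_{\D_{2\rho}} \nu(B(\zeta,s)) \, dA \leq \pi s^2 m(3 \rho).
\end{align*}
We use this for $s \leq \rho \, m(3\rho)^{-1/2}$, and $\brs{E_s} \leq 4 \pi \rho^2$
for larger $s$, to get
\begin{align*}
\int_{\D_{2 \rho}} \frac{dA}{r(\zeta)} = \int_0^{\infty} \frac{\brs{E_s}}{s^2} ds
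\leq C \rho \, m(3 \rho)^{1/2}.
\end{align*}
Averaging (\ref{stokes}) over radii in $[\rho,2\rho]$ now yields $m(\rho) \leq C m(3
\rho)^{1/2}$, with $C \geq 1$ independent of $\rho$. Hence $m(\rho) \leq C^2 m(3^k
\rho)^{2^{-k}}$ for all $k$. As $w'$ is bounded, $m$ grows at most quadratically.
Letting $k \to \infty$ gives $m(\rho) \leq C^2$.

\smallskip
\noindent \emph{Step 4: The curve is constant.} By (F3), $w$ extends to
$\mathbb{CP}^1$. So we may take $\Omega = \{ \brs{\zeta} > \rho_0 \}$ for large
$\rho_0$. In the coordinates $\zeta' = 1/\zeta$, $\eta' = 1/\eta$ the equations
(\ref{phieq}) keep their form, and their right sides are smooth across the polar set
$\{ \zeta' \eta' = 0 \}$. The bounded function $\phi$ therefore extends smoothly
across this set, and $\Gamma = O(\brs{\zeta}^{-2})$ at infinity. By (\ref{stokes}),
$\nu = 0$. This is a contradiction.
\end{proof}
\end{prop}

Lemma \ref{fbound} and Propositions \ref{brody} and \ref{lowerbound} together give
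\begin{align} \label{glower}
g_t \geq c \, t \, h \qquad \mbox{on } [0,T).
\end{align}
Fix $t_0 > 0$. From now on constants may also depend on $t_0$. By (\ref{glower}) the
lemmas of \S \ref{evolution} apply on $[t_0,T)$.

\subsection{Estimates for the time derivative of the potential}

\begin{prop} \label{fdot} Given the setup above, $|\dot{f}| + |\del \dot{f}|_g \leq
C$ on $[3t_0,T)$.
\begin{proof} By Lemma \ref{fev}, $L((t - t_0) \dot{f} - f) = O(1)$. The maximum
principle and Lemma \ref{fbound} give $|\dot{f}| \leq C$ on $[2t_0,T)$. On this
interval $L \dot{f}^2 \leq - 2 |\del \dot{f}|_g^2 + C$. By Lemma \ref{gradfdotev}, for
a large constant $C_1$,
\begin{align*}
L \Big( (t - 2t_0) |\del \dot{f}|_g^2 + C_1 \tr_g h + C_1 \dot{f}^2 \Big) \leq C.
\end{align*}
A second application of the maximum principle finishes the proof.
\end{proof}
\end{prop}

\subsection{Metric upper bound}

\begin{prop} \label{upper} Given the setup above, $S \leq C$ on $[4t_0,T)$, and
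$\|f_t\|_{C^k} \leq C_k$ on $[5t_0,T)$ for every $k$.
\begin{proof} Let
\begin{align*}
\Sigma(t) = \sup_M S, \qquad N(t) = 1 + \sup_M \brs{\del f}_h, \qquad
\Lambda(t) = \frac{\Sigma(t)^{1/2}}{N(t)}.
\end{align*}
We first bound $\Lambda$. Let $[t_1,t_2] \subset [3t_0,T)$. By Lemma \ref{gradfev},
$L ((t - t_1) S + C_1 \brs{\del f}_h^2) \leq C N^2$ for large $C_1$. Hence
\begin{align} \label{bernstein}
(t_2 - t_1) \Sigma(t_2) \leq C \sup_{[t_1,t_2]} N^2.
\end{align}
On the other hand, Proposition \ref{fdot} gives $|\del \dot{f}|_h \leq (\tr_h g)^{1/2}
|\del \dot{f}|_g \leq C \Sigma^{1/2}$. So the locally Lipschitz function $N$ satisfies
\begin{align} \label{Nlip}
\brs{(\log N)'} \leq C \Lambda \qquad \mbox{almost everywhere on } [3t_0,T).
\end{align}
Fix $T' < T$, and let $t_2$ maximize $(t - 3t_0) \Lambda(t)$ on $[3t_0,T']$. Suppose
the maximum exceeds $2$, and put $t_1 = t_2 - \Lambda(t_2)^{-1}$. Then $t_1 - 3t_0
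\geq \frac{1}{2}(t_2 - 3t_0)$, so $\Lambda \leq 2 \Lambda(t_2)$ on $[t_1,t_2]$. By
(\ref{Nlip}), $N \leq C N(t_2)$ on this interval, and (\ref{bernstein}) becomes
$\Lambda(t_2) \leq C$. In either case the maximum is bounded, and therefore
\begin{align} \label{HMWest}
\Sigma^{1/2} \leq C N \qquad \mbox{on } [4t_0,T).
\end{align}

Next we bound $N$ in terms of $\Sigma$. In a product chart, $f + C \brs{z_+}^2$ is a
bounded plurisubharmonic function of $z_+$, with Laplacian at most $C \Sigma$. The
same holds for $- f + C \brs{z_-}^2$ as a function of $z_-$. Lemma \ref{osc} and the
gradient estimate for the Poisson equation on a ball of radius $r$ give
\begin{align*}
N \leq \frac{C}{r \brs{\log r}} + C r \Sigma \qquad \mbox{for all small } r.
\end{align*}
Take $r = \eta \Sigma^{-1/2}$ and combine this with (\ref{HMWest}):
\begin{align*}
1 \leq \frac{C}{\eta \log (\Sigma^{1/2}/\eta)} + C \eta.
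\end{align*}
Choosing $\eta$ small, we obtain $\Sigma \leq C$. Theorem \ref{JSthm} now bounds all
derivatives of $g$ on $[5t_0,T)$. Since $\Delta_h f = \tr_{h_+} (g - \hat{g}_t) -
\tr_{h_-} (g - \hat{g}_t)$, elliptic estimates bound all derivatives of $f$.
\end{proof}
\end{prop}

\section{Regularization of potentials} \label{regularization}

\subsection{Comparison of mollifications}

Let $\rho$ be a smooth radial probability density on $\C^m$, positive on the open
unit ball and zero outside it, and let $\rho_r(y) = r^{-2m} \rho(y/r)$. For a
$(1,0)$-vector $\xi$ we write $\xi u = \del u(\xi)$ and $u_{\xi \bar{\xi}} = \xi^a
\bar{\xi}^b \del_a \del_{\bar{b}} u$.

\begin{lemma} \label{moll} Let $u$ be plurisubharmonic on the unit ball of $\C^m$,
with $\brs{u} \leq B$, and let $\Phi$ be a biholomorphism defined near the closed unit
ball. Set $u_r = u * \rho_r$ and $u_r^{\Phi} = ((u \circ \Phi^{-1}) * \rho_r) \circ
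\Phi$. There are $r_0, C > 0$ and $\ell > 1$, depending only on $m$, $B$ and $C^2$
bounds for $\Phi^{\pm 1}$, such that for $r \leq r_0$ and $\brs{\xi} = 1$ we have, at
the origin,
\begin{align*}
\brs{u_r - u_r^{\Phi}} \leq \frac{C}{\brs{\log r}}, \qquad
\brs{\xi (u_r - u_r^{\Phi})}^2 \leq \frac{C}{\brs{\log r}} \big( 1 + (u_{\ell
r})_{\xi \bar{\xi}} \big).
\end{align*}
\begin{proof} By approximation we may assume that $u$ is smooth. Write $u_r(0) = \int
u \, \mu$ and $u_r^{\Phi}(0) = \int u \, \mu'$. The probability densities $\mu, \mu'$
are $O(r^{-2m})$ with gradients $O(r^{-2m-1})$, and for suitable $\ell$ they are
supported in $B_{\ell r/4}$. Both reproduce the value at $0$ of any holomorphic
function. Lemma \ref{osc} on $B_{\ell r}$ gives the first estimate. After an
integration by parts against a cutoff function, it also gives
\begin{align} \label{mass}
r^{2 - 2m} \int_{B_{\ell r/2}} \sum_a u_{a \bar{a}} \leq \frac{C}{\brs{\log r}}.
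\end{align}

Let $X$ be the holomorphic vector field with $X(0) = \xi$ which is constant in the
coordinates $\Phi$. At the origin,
\begin{align*}
\xi (u_r - u_r^{\Phi}) = \int (\xi u)(\mu - \mu') + \int ((\xi - X) u) \, \mu'.
\end{align*}
In the last integral $\xi - X = O(r)$ and $\del X = O(1)$. Replacing $u$ by $u - u_*$
and integrating by parts, Lemma \ref{osc} bounds this integral by $C/\brs{\log r}$.

For the other integral, use (F6) to solve $\delb v = \delb (\xi u)$ on $B_{\ell r/2}$.
Then $\xi u - v$ is holomorphic, so we may replace $\xi u$ by $v$. Since $u$ is
plurisubharmonic, $|\delb (\xi u)|^2 \leq C u_{\xi \bar{\xi}} \sum_a u_{a \bar{a}}$.
By the Cauchy-Schwarz inequality,
\begin{align*}
\brs{\int (\xi u)(\mu - \mu')}^2 \leq C \Big( r^{-2m} \int_{B_{\ell r/2}} u_{\xi
\bar{\xi}} \Big) \Big( r^{2-2m} \int_{B_{\ell r/2}} \sum_a u_{a \bar{a}} \Big).
\end{align*}
The first factor is at most $C (u_{\ell r})_{\xi \bar{\xi}}(0)$, and the second is
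bounded by (\ref{mass}).
\end{proof}
\end{lemma}

To remove the change of scale from $r$ to $\ell r$, we average over scales. Let
$\nu_{\delta}$ be the probability measure on $[\delta,r_0]$ proportional to $r^{-2}
dr$, and put $\rho^{\delta} = \int \rho_r \, d\nu_{\delta}(r)$. Then
\begin{align*}
\eps(\delta) := \int \brs{\log r}^{-1} d \nu_{\delta}(r) \to 0 \qquad \mbox{as }
\delta \to 0.
\end{align*}
We have $0 \leq (u_r)_{\xi \bar{\xi}} \leq C r^{-2}$, so a change of variable gives
$\int (u_{\ell r})_{\xi \bar{\xi}} \, d\nu_{\delta} \leq \ell \int (u_r)_{\xi
\bar{\xi}} \, d\nu_{\delta} + C$. Let $u^{\delta}$ and $u^{\delta,\Phi}$ be the two
mollifications by $\rho^{\delta}$. Lemma \ref{moll} and the Cauchy-Schwarz inequality
yield
\begin{align} \label{mixed}
|u^{\delta} - u^{\delta,\Phi}| \leq C \eps(\delta), \qquad
|\xi(u^{\delta} - u^{\delta,\Phi})|^2 \leq C \eps(\delta) \big( 1 + u^{\delta}_{\xi
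\bar{\xi}} \big).
\end{align}

\subsection{Proof of Theorem \ref{mainthm2}}

\begin{proof}[Proof of Theorem \ref{mainthm2}] Let $\{\chi_i\}$ be a partition of
unity subordinate to a finite atlas of product charts $(z_+^i,z_-^i)$. Near $\supp
\chi_i \cap \supp \chi_j$, the pair $(z_+^i,z_-^j)$ is again a local product chart.
Taking $r_0$ small, we let $f_{ij}$ be the convolution of $f_0$ with $\rho^{\delta}
\otimes \rho^{\delta}$ in these coordinates. Let $\gw_{ij} \geq 0$ be the
corresponding convolution of the current $\hat{\gw} + \square f_0$. Define
\begin{align*}
u_{ijk} = f_{ij} - f_{kj}, \qquad v_{ijk} = f_{ij} - f_{ik}.
\end{align*}
Thus $u_{ijk}$ compares two mollifications in $z_+$, and $v_{ijk}$ two mollifications
in $z_-$. At each point, indices will range over those $i$ for which $\supp \chi_i$
contains the point.

Write $\eps = \eps(\delta)$. For a real $(1,1)$-form $\alpha$, let $\alpha(\xi)$ be
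the associated Hermitian quadratic form. We only consider vectors with
$\hat{\gw}(\xi) = 1$. We have
\begin{align} \label{reg1}
\square f_{ij} = \gw_{ij} - \hat{\gw} + O(\eps), \qquad
\brs{u_{ijk}} + \brs{v_{ijk}} \leq C \eps,
\end{align}
and
\begin{gather} \label{reg2}
\begin{split}
\brs{\xi u_{ijk}}^2 &\leq C \eps (1 + \gw_{ij}(\xi)) \qquad \mbox{for } \xi \in T_+,\\
\brs{\xi v_{ijk}}^2 &\leq C \eps (1 + \gw_{ij}(\xi)) \qquad \mbox{for } \xi \in T_-.
\end{split}
\end{gather}
The first statement holds because $\hat{\gw}$ is smooth and $\int r \, d\nu_{\delta}
\leq C \eps$. For the bounds on $u_{ijk}$, mollify $f_0$ in $z_-^j$, freeze this
variable, and add $C |z_+^i|^2$. The result is a bounded plurisubharmonic function of
$z_+^i$, to which we apply (\ref{mixed}) after a fixed rescaling. The added smooth
term contributes only $O(\eps)$. The bounds on $v_{ijk}$ follow in the same way from
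$-f_0$.

We have no bound for $\xi v_{ijk}$ when $\xi \in T_+$, or for $\xi u_{ijk}$ when $\xi
\in T_-$. The following quadratic terms absorb these derivatives. Put $\chi_{ijk} =
\chi_i \chi_j \chi_k$ and
\begin{align*}
F^0 = \sum \chi_i \chi_j f_{ij}, \qquad \mathcal U = \sum \chi_{ijk} u_{ijk}^2, \qquad
\mathcal V = \sum \chi_{ijk} v_{ijk}^2, \qquad F = F^0 + \eps^{-1/2} (\mathcal V -
\mathcal U).
\end{align*}
We claim that $\hat{\gw} + \square F \geq - C \eps^{1/2} \hat{\gw}$ for small $\delta$.
Both sides are block diagonal, so it suffices to test vectors in $T_+$ and in $T_-$.
Fix such a vector $\xi$, and let
\begin{align*}
Q = 1 + \sum \chi_i \chi_j \gw_{ij}(\xi), \qquad D_u = \sum \chi_{ijk} \brs{\xi
u_{ijk}}^2, \qquad D_v = \sum \chi_{ijk} \brs{\xi v_{ijk}}^2.
\end{align*}
A smooth nonnegative function $\chi$ on $M$ satisfies $\brs{\del \chi}^2 \leq C \chi$.
Since $\sum \chi_k = 1$ and $\sum \xi \chi_i = 0$,
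\begin{align*}
\Big| \sum \xi (\chi_i \chi_j) \, \bar{\xi} f_{ij} \Big| = \Big| \sum (\xi \chi_i)
\chi_j \chi_k \, \bar{\xi} u_{ijk} + \sum \chi_i (\xi \chi_j) \chi_k \, \bar{\xi}
v_{ijk} \Big| \leq C \big( D_u^{1/2} + D_v^{1/2} \big).
\end{align*}
Also $\sum (\chi_i \chi_j)_{\xi \bar{\xi}} f_{ij} = O(\eps)$, because the coefficients
sum to zero and the $f_{ij}$ differ by $O(\eps)$. With (\ref{reg1}) this gives
\begin{align} \label{reg3}
(\hat{\gw} + \square F^0)(\xi) \geq Q - 1 - C \eps - C \big( D_u^{1/2} + D_v^{1/2}
\big).
\end{align}
Next, (\ref{reg1}) gives $|(u_{ijk})_{\xi \bar{\xi}}| \leq \gw_{ij}(\xi) +
\gw_{kj}(\xi) + C \eps$. Expanding $\mathcal U_{\xi \bar{\xi}}$ we obtain
$|\mathcal U_{\xi \bar{\xi}} - 2 D_u| \leq C \eps (Q + D_u^{1/2})$, and likewise for
$\mathcal V$. So for small $\delta$,
\begin{align} \label{reg4}
\brs{\mathcal U_{\xi \bar{\xi}} - 2 D_u} \leq D_u + C \eps Q, \qquad
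\brs{\mathcal V_{\xi \bar{\xi}} - 2 D_v} \leq D_v + C \eps Q.
\end{align}
If $\xi \in T_+$, then $D_u \leq C \eps Q$ by (\ref{reg2}), and $\square(\mathcal V -
\mathcal U)(\xi) = \mathcal V_{\xi \bar{\xi}} - \mathcal U_{\xi \bar{\xi}}$. From
(\ref{reg3}), (\ref{reg4}) and $Q \geq 1$ we get
\begin{align*}
(\hat{\gw} + \square F)(\xi) \geq Q - 1 - C \eps^{1/2} Q + \eps^{-1/2} D_v - C
D_v^{1/2} \geq (1 - C \eps^{1/2}) Q - 1 \geq - C \eps^{1/2}.
\end{align*}
If $\xi \in T_-$, then $D_v \leq C \eps Q$ and $\square(\mathcal V - \mathcal U)(\xi) =
\mathcal U_{\xi \bar{\xi}} - \mathcal V_{\xi \bar{\xi}}$. The same computation applies
with $u$ and $v$ exchanged, and the claim follows.

It follows that $f^{\delta} = (1 - 2 C \eps^{1/2}) F$ satisfies $\hat{\gw} + \square
f^{\delta} > 0$. Moreover $\brs{F - F^0} \leq C \eps^{3/2}$ and $\brs{F^0} \leq
\|f_0\|_{L^{\infty}}$. As $\delta \to 0$ we have $F^0 \to f_0$ in $L^1$, and uniformly
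if $f_0$ is continuous. The theorem follows.
\end{proof}

\section{Proof of Theorems \ref{mainthm1} and \ref{mainthm3}} \label{proofs}

\begin{proof}[Proof of Theorem \ref{mainthm1}] Suppose first that $f_0$ is smooth and
$\hat{\gw} + \square f_0 > 0$. Equation (\ref{flow}) is strictly parabolic, so it has a
smooth solution on a maximal interval $[0,T)$. If $T < \tau^*$, then (\ref{glower}) and
Proposition \ref{upper} show that $f_t$ converges smoothly as $t \to T$ and that the
limiting metric is positive. The solution then extends, which is a contradiction. So
$T = \tau^*$, and the estimates in (1) are Lemma \ref{fbound}, (\ref{glower}) and
Proposition \ref{upper}.

These smooth solutions have a uniform modulus of continuity in $L^1$ at $t = 0$. Indeed,
integrating by parts twice and using Lemma \ref{fbound}, we have $\int_M \tr_h g \,
dV_h \leq C$. By (\ref{flow}) and (\ref{glower}), $|\dot{f}| \leq C (1 + \brs{\log t} +
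\tr_h g)$. Hence
\begin{align} \label{L1}
\|f_t - f_0\|_{L^1} \leq C t (1 + \brs{\log t}) \qquad \mbox{on } (0,\tau],
\end{align}
where $C$ depends on $f_0$ only through a bound for its sup norm.

For general $f_0$, take the approximations $f^j$ of Theorem \ref{mainthm2} and let
$f^j_t$ be the solutions starting from them. They satisfy (1) and (\ref{L1}) with
constants independent of $j$. A subsequence therefore converges smoothly on compact
subsets of $M \times (0,\tau^*)$, to a solution $f$ which satisfies (1) and (\ref{L1}).

The difference of two solutions of (\ref{flow}) solves a linear parabolic equation with
no zeroth order term, so its sup norm is nonincreasing. If $f_0$ is continuous, the
$f^j_t$ are thus uniformly Cauchy on $M \times [0,\tau^*)$, and $f$ is continuous up to
$t = 0$. Applying the same principle from time $s$ and letting $s \to 0$ gives
uniqueness. This proves (2), and (3) follows from (2) and the first paragraph.
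\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm3}] Suppose the maximal existence time $T$ is
less than $\tau_A^*$. By convexity, the Aeppli classes $[\gw_t]$, $0 \leq t < T$, contain
metrics which are uniformly bounded below. The area of a holomorphic map $\mathbb{CP}^1
\to M$ depends only on the Aeppli class, and by (F1) the $h$-area of a nonconstant one is
at least $\eps_0$. So there is $\delta > 0$ such that every nonconstant such map has
$g_t$-area greater than $3 \delta$ for all $t < T$, with area normalized as in
\S \ref{discs}. By (F2) and (F3), $p$ is bounded on
\begin{align*}
\mathcal X = \{ (w,t) \ | \ t_1 \leq t \leq t_2, \ A_t(w) \leq 3 \delta \}
\end{align*}
whenever $t_1 \leq t_2 < T$. We have to make such a bound uniform as $t_2 \to T$.

Fix $t_1 \in [0,T)$ with $(2n+1)(T - t_1) < \delta$. Choose $R > 0$ such that $p(w) \leq
R$ whenever $A_{t_1}(w) \leq 3 \delta$. Let $\varphi$ be smooth and nondecreasing, equal
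to $0$ on $[0,R]$ and to $2 \delta$ on $[2R,\infty)$. As in the proof of Proposition
\ref{lowerbound}, the function
\begin{align*}
A_t(w) - \varphi(p(w)) + (2n+1)(t - t_1)
\end{align*}
attains its infimum on $\mathcal X$. At a negative minimum we would have $t > t_1$,
$p(w) > 0$ and $A_t(w) < 2 \delta$. Then $w$ would be $\varphi$-extremal with $\dt A_t(w)
\leq -(2n+1)$, contrary to Proposition \ref{extremal}. So the function is nonnegative.
Consequently, for all $t \in [t_1,T)$, the inequality $A_t(w) \leq \delta$ forces
$\varphi(p(w)) < 2 \delta$, and so $p(w) \leq 2R$.

Proposition \ref{lowerbound} now shows that $g_t \geq c h$ on $[0,T)$ for some $c > 0$.
Apply Theorem \ref{JSthm} with $\hat{\gw} = \gw_0$ and $\beta_0 = 0$. We get $LS \leq
CS$, so $S$ is bounded on $[0,T)$, and hence so are all derivatives of $g_t$. The flow
extends past $T$, a contradiction.
\end{proof}

\end{document}
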